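\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2.7cm,bottom=2.7cm,left=3.1cm,right=3.1cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{def*}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bd}{\partial\Gamma}
\newcommand{\Gb}{\overline{\Gamma}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}

\title{Rigidity of random walks with equivalent harmonic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the inverse problem for the harmonic measure of finitely supported admissible random walks on free groups, surface groups and a wider class of hyperbolic groups. Two harmonic measures are either singular, or they become equal once the walks are started from suitable finitely supported distributions. In the second case, suitable local averages of the two Green functions agree outside a finite set. On a free group, two walks share their harmonic measure exactly when $1-\mu_1$ and $1-\mu_2$ have a common right divisor of mass zero in the group algebra. This answers a question of B\'enard.
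\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{What a harmonic measure remembers}

Let $\Gamma$ be a non-elementary word hyperbolic group and $\mu$ a finitely supported probability measure on $\Gamma$. We assume that $\mu$ is \emph{non-elementary}: the semigroup generated by its support contains two elements of infinite order with no common fixed point in the Gromov boundary $\bd$. If this semigroup is all of $\Gamma$, we call $\mu$ \emph{admissible}. The product $Z_n=g_1\cdots g_n$ of independent increments of law $\mu$ converges almost surely to a point $Z_\infty\in\bd$, and the law $\nu$ of $Z_\infty$ is the \emph{harmonic measure} of $\mu$.

The measure $\nu$ does not determine $\mu$, since $\mu*\mu$ has the same harmonic measure. This raises the following inverse problem.

\medskip
\noindent\emph{When do two walks have the same harmonic measure, or harmonic measures in the same class?}
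\medskip

B\'enard \cite{Ben22} found necessary conditions by studying the winding of geodesic rays. The class of $\nu$ determines the mean of $\mu$ in the abelianization, and its covariance in the centered case, both divided by the rate of escape. He asked for a simple condition, necessary and sufficient, for two finitely supported walks on a free group to have the same harmonic measure \cite[Section 6]{Ben22}. We give such conditions, for the measure and for its class, on a family of groups that contains all finitely generated non-elementary Fuchsian groups. We begin with three corollaries. The general statements follow in Section \ref{sec-main}.

Below, $\mu_1,\mu_2$ are finitely supported and $\nu_1,\nu_2$ are their harmonic measures. We write $R=\R[\Gamma]$ for the convolution algebra of finitely supported functions, $1$ for its unit, and $\eps(a)=\sum_g a(g)$ for the \emph{mass} of $a\in R$.

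\bigskip
\noindent{\bf (I) Free groups}. Here the problem is one of factorization in $R$. Recall that every non-zero non-invertible element of $R$ is a product of irreducible elements \cite{Cohn}.

\begin{cor}\label{cor-free}
Let $\Gamma$ be a finitely generated non-abelian free group and let $\mu_1,\mu_2$ be non-elementary.
\begin{itemize}
\item[(a)] We have $\nu_1=\nu_2$ if and only if there are $q_1,q_2,d\in R$ such that
$$1-\mu_1=q_1*d,\qquad 1-\mu_2=q_2*d,\qquad \eps(d)=0.$$
\item[(b)] In a factorization of $1-\mu_i$ into irreducible elements, exactly one factor $d_i$ has mass zero. Suppose $\mu_1,\mu_2$ are admissible. Then $\nu_1,\nu_2$ are equivalent if the left modules $R/Rd_1$ and $R/Rd_2$ are isomorphic, and mutually singular otherwise.
\end{itemize}
\end{cor}

Part (a) answers B\'enard's question. Part (b) says that the harmonic measure class retains one irreducible factor of $1-\mu$ and nothing else.

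\bigskip
\noindent{\bf (II) Fuchsian groups}. If the walk starts from a random point of law $a$, its limit has law $a*\nu$, which is equivalent to $\nu$ when $\mu$ is admissible. This accounts for every coincidence between measure classes.

\begin{cor}\label{cor-fuchs}
Let $\Gamma\le PSL_2(\R)$ be finitely generated, discrete and non-elementary, and let $\mu_1,\mu_2$ be admissible. Their harmonic measures on the circle are mutually singular, unless
$$a_1*\nu_1=a_2*\nu_2$$
for some \emph{finitely supported} probability measures $a_1,a_2$ on $\Gamma$.
\end{cor}

In particular, whenever the density $d\nu_2/d\nu_1$ exists, it is a quotient of two finite positive combinations of Martin kernels.

\bigskip
\noindent{\bf (III) Surface groups}. On a surface group, equality of harmonic measures always comes from finitely many identities between finitely supported functions.

\begin{cor}\label{cor-surf}
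Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least $2$, and let $\mu_1,\mu_2$ be admissible. Then $\nu_1=\nu_2$ if and only if
\begin{equation}\label{eq-stable}
\begin{pmatrix}1-\mu_1&b_1\\ 1-\mu_2&b_2\end{pmatrix}\oplus I_k=\bX\bY
\end{equation}
for some $b_1,b_2\in R$ of non-zero mass, some $k\ge0$, and some matrices $\bX,\bY$ over $R$ of sizes $(k+2)\times(k+1)$ and $(k+1)\times(k+2)$. For walks with rational weights, there is an algorithm deciding whether $\nu_1=\nu_2$.
\end{cor}

\subsection{Rigidity of Green functions}\label{sec-main}

Our main results concern non-elementary hyperbolic groups satisfying the following condition.
\begin{itemize}
\item[(H)] Either $\Gamma$ has infinitely many ends, or $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex and has a finite index subgroup that splits over a two-ended subgroup.
\end{itemize}
The first case includes virtually free groups. The second includes cocompact Fuchsian groups, see \cite{BW} for their cubulation.

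Fix a word length $|\cdot|$. To $\mu_i$ we attach its \emph{rate of escape} $\lambda_i=\lim|Z_n|/n$ and its \emph{Green function} $G_i=\sum_{n\ge0}\mu_i^{*n}$.

\begin{thm}[Walks with equivalent harmonic measures]\label{thm-class}
Let $\Gamma$ satisfy \emph{(H)} and let $\mu_1,\mu_2$ be finitely supported and admissible. The following are equivalent.
\begin{enumerate}
\item The measures $\nu_1,\nu_2$ are not mutually singular.
\item The ratio $G_1/G_2$ is bounded away from $0$ and $\infty$.
\item There are finitely supported probability measures $a_1,a_2$ with $a_1*\nu_1=a_2*\nu_2$.
\item There are finitely supported probability measures $a_1,a_2,b_1,b_2$ such that, outside a finite subset of $\Gamma$,
$$\lambda_1\,a_1*G_1*b_1=\lambda_2\,a_2*G_2*b_2 .$$
\end{enumerate}
\end{thm}

\begin{thm}[Walks with equal harmonic measures]\label{thm-equal}
Under the same assumptions, $\nu_1=\nu_2$ if and only if there are finitely supported probability measures $b_1,b_2$ such that
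$$\lambda_1\,G_1*b_1=\lambda_2\,G_2*b_2\quad\text{on }\Gamma.$$
\end{thm}

\noindent{\bf Examples}. 1. Let $0\le\tau\le\mu_1$ and $1-\mu_2=(1+\tau)*(1-\mu_1)$. Then $\mu_2$ is the law of the first walk at a randomized stopping time, and $\nu_2=\nu_1$. Here $G_1=G_2*(1+\tau)$.

\smallskip
2. If instead $1-\mu_2=(1-\mu_1)*(1+\tau)$, then $\nu_1$ is proportional to $(1+\tau)*\nu_2$.

\smallskip
3. If $\mu_1=\alpha*\beta$ and $\mu_2=\beta*\alpha$ for probability measures $\alpha,\beta$, then $\nu_2=\beta*\nu_1$ and $\beta*G_1=G_2*\beta$.

\bigskip
\noindent{\bf Remarks}. 1) The equivalence of the first two items of Theorem \ref{thm-class} is of a familiar kind, see \cite{BHM}. The new point is that a comparison up to constants forces an exact identity, with measures $a_i,b_i$ of finite support.

2) Condition (H) excludes fundamental groups of closed hyperbolic $3$-manifolds and Kazhdan groups. We do not know whether the theorems hold for them.

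\bigskip
\noindent{\bf Historical comments}. Stopping times are the usual way to produce walks with the same boundary \cite{For}, and the problem of describing all such walks is stated in \cite{FM}. A nearest neighbour walk on a free group is determined among nearest neighbour walks by its harmonic measure; see Kaimanovich \cite{Kai26} for this and for the earlier literature. Forghani and Kaimanovich \cite{FK} compare the harmonic measures of an explicit family of walks on the modular group.

The comparison of one harmonic measure with the Lebesgue measure is the subject of the singularity conjecture of Kaimanovich and Le Prince \cite{KLP}. For cocompact Fuchsian groups, it was proved recently by B\'enard \cite{Ben26} and by Kosenko and Tiozzo \cite{KT}. Bogachev \cite{Bog} extended it to cocompact real hyperbolic lattices with a convex cocompact codimension-one subgroup. We take two ideas from these works. Kosenko and Tiozzo factor the Na\"im kernel through a neighbourhood of an axis, and Bogachev measures the size of such a factorization by a von Neumann dimension. In their setting, a finite dimension for the walk contradicts an infinite one for the Lebesgue measure. When two walks are compared, both dimensions are finite, and the task is to turn an analytic coincidence into an algebraic one. On free groups, our argument is close in spirit to the rationality criterion of Duchamp and Reutenauer \cite{DR}.

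\subsection{Strategy and organization of the paper}

The class of $\nu$ determines the Na\"im kernel up to normalization, hence the net flux of bi-infinite trajectories through any cut of $\Gamma$. This flux is a sum, over the edges of the cut, of products of two Martin kernels. For a finite cut, comparing the sums given by the two walks yields finite linear relations between translates of $\nu_1$ and $\nu_2$.

A surface group has no such cut. The thinnest ones follow the axis of an element $\gamma$, and they only give infinite relations. We therefore take a second cut crossing the first, and compare the fluxes into one of the four quadrants. The difference of the fluxes through half of the axis is then a series of Martin kernels along the first cut, and also a series along the second. We prove that the functions having both expansions form a \emph{finite-dimensional} space. This reduces the problem to linear algebra over the principal ideal domain $\R[\gamma,\gamma^{-1}]$.

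\smallskip
Section \ref{sec-green} collects what we need on Green functions. Section \ref{sec-flux} establishes the flux identities and the finite-dimensionality statement. Section \ref{sec-proof} proves Theorems \ref{thm-class} and \ref{thm-equal}. Section \ref{sec-factor} derives the corollaries, and Section \ref{sec-open} lists some questions.

\section{Green functions and the Na\"im kernel}\label{sec-green}

We explain how to pass between the Green function and the boundary.

From now on we omit the symbol $*$. For functions on $\Gamma$, we set $\check f(x)=f(x^{-1})$, and $f\equiv f'$ means that $f-f'\in R$. Given $\mu$, we put $p=1-\mu$ and $G(x,y)=G(x^{-1}y)$, so that $pG=Gp=1$. The reflected walk $\check\mu$ has Green function $\check G$ and the same rate of escape $\lambda$. We call $\check\nu$ its harmonic measure. We write $\Gb=\Gamma\cup\bd$, and $c$ denotes positive constants that may change from line to line.

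\subsection{Potentials}

In this subsection $\mu$ is finitely supported and non-elementary. We use the following standard facts \cite{Kai00,Woess}. The measure $\nu$ is the only probability measure on $\bd$ with $\mu\nu=\nu$, it has no atom, and $\lambda>0$. The support of $\mu$ generates a non-amenable group, so convolution by $\mu$ has spectral radius less than $1$ on $\ell^2(\Gamma)$. Hence $\mu^n(x)\le c\rho^n$ for some $\rho<1$, and $G$ is a bounded convolution operator on $\ell^2(\Gamma)$. In particular $G$ tends to $0$ at infinity.

\begin{lemma}[Occupation measure]\label{lem-occ}
For $a,b\in R$, we have the weak convergence of measures on $\Gb$
$$\frac1n\sum_{|x|\le n}(aGb)(x)\,\delta_x\longrightarrow\frac{\eps(b)}{\lambda}\,a\nu .$$
\end{lemma}

\begin{proof}
By linearity, take $a=\delta_g$ and $b=\delta_h$. The left-hand side is the expectation of
$$\frac1n\sum_{k\ge0}\one_{\{|gZ_kh|\le n\}}\,\delta_{gZ_kh},$$
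which converges almost surely to $\lambda^{-1}\delta_{gZ_\infty}$. Balls grow at most exponentially and $\mu^k\le c\rho^k$. So for a large enough constant $c_0$, the terms with $k>c_0n$ have total expectation tending to $0$. Dominated convergence applies to the other terms.
\end{proof}

\begin{lemma}[Truncation]\label{lem-trunc}
Let $f:\Gamma\to\R$ tend to $0$ at infinity and be positive outside a finite set. Suppose $p_if\in R$ for $i=1,2$. Then there is $f'\equiv f$ with $p_if'\ge0$ for $i=1,2$.
\end{lemma}

\begin{proof}
Let $F$ be a finite set outside of which $f>0$ and $p_if=0$. Let $F'$ be the union of $F$ and of the sets $sF$ for $s$ in the support of $\mu_1$ or $\mu_2$. Choose $\delta>0$ smaller than $f$ on $F'\setminus F$. Put $f'=\delta$ on $F$ and $f'=\min(f,\delta)$ elsewhere. Then $f'\equiv f$. If $f'(x)=\delta$, clearly $(\mu_if')(x)\le f'(x)$. Otherwise $x\notin F'$, and $(\mu_if')(x)\le(\mu_if)(x)=f(x)=f'(x)$.
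\end{proof}

\subsection{Boundary kernels}

Now let $\mu$ be admissible. Then $\nu$ is quasi-invariant with full support, and for fixed $g,h$ the ratio $G(gxh)/G(x)$ is bounded away from $0$ and $\infty$. The next statement follows from Ancona's inequalities and their strong form, which do not require symmetry. See \cite{Anc}, \cite{INO}, \cite[Theorems 1.2 and 4.10]{Gou} and \cite[Section 6]{CT}.

\begin{fact}\label{fact-naim}
The Na\"im kernel
$$\Theta(x,y)=\frac{G(x,y)}{G(x,e)\,G(e,y)}$$
extends to a continuous positive function on $\Gb\times\Gb\setminus\{(\xi,\xi):\xi\in\bd\}$. For $x\in\Gamma$, the Martin kernels
$$K(x,\cdot)=G(x,e)\,\Theta(x,\cdot),\qquad \check K(x,\cdot)=G(e,x)\,\Theta(\cdot,x)$$
restrict on $\bd$ to the densities $d(x\nu)/d\nu$ and $d(x\check\nu)/d\check\nu$. Moreover $G(e,x)K(x,\xi)\le G(e,e)$ for all $\xi\in\bd$, and $G(e,x)K(x,\xi)\ge c$ if $x$ lies on a geodesic ray from $e$ to $\xi$.
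\end{fact}

The definitions give, for $g\in\Gamma$ and $\eta\neq\xi$,
\begin{equation}\label{eq-equiv}
\Theta(\eta,\xi)=\check K(g,\eta)\,K(g,\xi)\,\Theta(g^{-1}\eta,g^{-1}\xi).
\end{equation}

Let $V$ be the space of signed measures on $\bd$ having a continuous density with respect to $\nu$. We identify $m\in V$ with its density $\xi\mapsto m(\xi)$. The action of $\Gamma$ on measures then reads
$$(gm)(\xi)=K(g,\xi)\,m(g^{-1}\xi).$$
The space $\check V$ is defined in the same way from $\check\nu$. An element of $V$ or $\check V$ is \emph{strictly positive} if its density is everywhere positive.

\begin{lemma}\label{lem-bal}
Let $a,b\in R$. If $\check b\check\nu$ is strictly positive, then $b+pR$ contains a non-negative element. If $a\nu$ is strictly positive, then so does $a+Rp$.
\end{lemma}

\begin{proof}
Put $f=Gb$. We have $f(x)/G(x)=\sum_h\check b(h)\check K(h,x^{-1})$, which tends to $(\check b\check\nu)(\eta)$ as $x^{-1}\to\eta\in\bd$. So $f$ is positive outside a finite set. Lemma \ref{lem-trunc} with $\mu_1=\mu_2=\mu$ gives $f'\equiv f$ such that $pf'=b+p(f'-f)\ge0$. The second claim is the first one for $\check\mu$.
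\end{proof}

We next check that the measure class determines the Na\"im kernel. Variants of this are well known, compare \cite{BHM,INO,KT}.

\begin{lemma}[Common Na\"im kernel]\label{lem-naim}
Let $\mu_1,\mu_2$ be admissible, with $\nu_1,\nu_2$ not mutually singular. There are continuous positive functions $\phi,\psi$ on $\bd$ such that $\nu_2=\phi\nu_1$, the measure $\psi\check\nu_1$ is proportional to $\check\nu_2$, and
\begin{equation}\label{eq-naim}
\Theta_1(\eta,\xi)=\psi(\eta)\,\phi(\xi)\,\Theta_2(\eta,\xi)\qquad(\eta\ne\xi).
\end{equation}
\end{lemma}

\begin{proof}
Since $\nu_1$ is quasi-invariant, the part of $\nu_2$ that is absolutely continuous with respect to $\nu_1$ is $\mu_2$-stationary. It is non-zero, so it equals $\nu_2$. By symmetry the two measures are equivalent. Let $\phi=d\nu_2/d\nu_1$. Computing the density of $x\nu_2$ in two ways gives $K_2(x,\xi)\phi(\xi)=K_1(x,\xi)\phi(x^{-1}\xi)$, that is,
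\begin{equation}\label{eq-cocycle}
\frac{G_2(x,e)}{G_1(x,e)}\,\phi(\xi)\,\Theta_2(x,\xi)=\phi(x^{-1}\xi)\,\Theta_1(x,\xi)
\end{equation}
for all $x$ and almost all $\xi$.

Let $Z_n$ be the $\mu_1$-walk. For bounded Borel $f$, the martingale $\int f(Z_n\xi)\,d\nu_1(\xi)$ converges almost surely to $f(Z_\infty)$. Apply this to $\arctan\phi$ and to its square. For almost every path, $\phi(Z_n\,\cdot)$ then tends in $\nu_1$-measure to the constant $\phi(Z_\infty)\in(0,\infty)$. Fix such a path, and a subsequence along which the convergence holds almost everywhere and $Z_n^{-1}$ tends to some $\eta_0\in\bd$. Taking $x=Z_n^{-1}$ in \eqref{eq-cocycle}, we find that $\phi$ is almost everywhere a constant multiple of $\Theta_1(\eta_0,\cdot)/\Theta_2(\eta_0,\cdot)$. So $\phi$ has a continuous positive version away from $\eta_0$. Using \eqref{eq-cocycle} for one $x$ with $x\eta_0\ne\eta_0$, it has such a version on all of $\bd$. Now \eqref{eq-cocycle} holds everywhere.

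Given $\eta\in\bd$, choose $x_n\to\eta$ such that $x_n^{-1}$ has a limit $\eta'$. Then $x_n^{-1}\xi\to\eta'$ for every $\xi\ne\eta$, and \eqref{eq-cocycle} yields \eqref{eq-naim} for some number $\psi(\eta)>0$. Formula \eqref{eq-naim} shows that $\psi$ is continuous. Combining \eqref{eq-equiv}, \eqref{eq-naim} and \eqref{eq-cocycle}, we get
$$\check K_1(g,\eta)\,\psi(g^{-1}\eta)=\check K_2(g,\eta)\,\psi(\eta),$$
which means $g(\psi\check\nu_1)=\check K_2(g,\cdot)\,\psi\check\nu_1$. As $\sum_g\check\mu_2(g)\check K_2(g,\cdot)=1$, the measure $\psi\check\nu_1$ is $\check\mu_2$-stationary. It is therefore proportional to $\check\nu_2$.
\end{proof}

\section{Flux through a wall}\label{sec-flux}

This section provides the cuts that we use, computes the flux through them, and compares series of Martin kernels along two different cuts. The measure $\mu$ is admissible.

\subsection{Walls}

For a subgroup $C\le\Gamma$, let $\Lambda_C\subseteq\bd$ be its limit set and $\Omega_C=\bd\setminus\Lambda_C$. If $\Omega_C$ is non-empty, then it is dense and $C$ acts on it properly discontinuously.

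A point $\xi\in\bd$ is \emph{regular} for a set $Y\subseteq\Gamma$ if $\one_Y$ is constant on the elements of $\Gamma$ close to $\xi$. We denote this constant by $\one_Y(\xi)$.

\begin{def*}
A \emph{$C$-wall} is a $C$-invariant set $Y\subseteq\Gamma$ such that, for every $r$, the pairs $(u,v)\in Y\times(\Gamma\setminus Y)$ with $|u^{-1}v|\le r$ form finitely many $C$-orbits.
\end{def*}

Every $\xi\in\Omega_C$ is regular for a $C$-wall. Indeed, a geodesic between two points close to $\xi$ stays close to $\xi$, hence far from $C$. If $\gamma$ has infinite order, we write $\gamma^\pm=\lim_{n\to\pm\infty}\gamma^n$.

\begin{lemma}\label{lem-walls}
Assume \emph{(H)}. There are $\gamma\in\Gamma$ and, for $C=\langle\gamma\rangle$, a $C$-wall $A$ such that $\one_A$ takes both values on $\Omega_C$, and one of the following holds.
\begin{itemize}
\item[(a)] $\gamma=e$.
\item[(b)] $\gamma$ has infinite order, and there are a subgroup $D$ and a $D$-wall $B$ such that $\gamma^\pm\in\Omega_D$, $\one_B(\gamma^+)=1$ and $\one_B(\gamma^-)=0$.
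\end{itemize}
\end{lemma}

\begin{proof}
If $\Gamma$ has infinitely many ends, remove from the Cayley graph a finite set leaving at least two infinite components, and let $A$ be one of them. This is case (a).

Otherwise, let a finite index subgroup $\Gamma'$ act on the Bass--Serre tree of the splitting. Choose a $\Gamma'$-equivariant map from $\Gamma$ to the vertices of the tree, and let $A$ be the preimage of one side of an edge. Pairs at distance at most $r$ form finitely many $\Gamma'$-orbits, and the images of such a pair are separated by finitely many edges. Hence $A$ is a wall for the stabilizer of our edge. This stabilizer is two-ended, so $A$ is a $\langle\gamma\rangle$-wall for any element $\gamma$ of infinite order in it. Some $g\in\Gamma'$ translates along a line of the tree through our edge. As $g$ and $\gamma$ have no non-trivial common power, $g^\pm\in\Omega_C$. Moreover $\one_A(g^+)\neq\one_A(g^-)$.

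In the cube complex, an axis of $\gamma$ crosses some hyperplane $\mathfrak h$ transversally \cite[Section 2.4]{CS}. By convexity, the distance to $\mathfrak h$ tends to infinity at both ends of the axis. Let $\mathfrak h^+$ be the half-space containing the positive end, $D$ its stabilizer, and $B=\{x:xo\in\mathfrak h^+\}$ for a fixed vertex $o$. The counting argument above shows that $B$ is a $D$-wall. The orbit $Do$ stays at bounded distance from the convex set $\mathfrak h$, so $\gamma^\pm\notin\Lambda_D$.
\end{proof}

\subsection{The flux identities}

For $Y\subseteq\Gamma$ and $u,v\in\Gamma$, put
$$j_Y(u,v)=\mu(u^{-1}v)\big(\one_Y(v)-\one_Y(u)\big).$$
We call $(u,v)$ an \emph{edge of $Y$} if $j_Y(u,v)\ne0$. The next lemma is a signed version of the factorization used in \cite{KT,Bog}.

\begin{lemma}[Flux identities]\label{lem-flux}
Let $x\in\Gamma$ and let $\eta,\xi$ be regular for $Y$. Then
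\begin{align*}
\big(\one_Y(\xi)-\one_Y(x)\big)K(x,\xi)&=\sum_{u,v}G(x,u)\,j_Y(u,v)\,K(v,\xi),\\
\big(\one_Y(\xi)-\one_Y(\eta)\big)\Theta(\eta,\xi)&=\sum_{u,v}\check K(u,\eta)\,j_Y(u,v)\,K(v,\xi),
\end{align*}
where the last left-hand side is $0$ if $\eta=\xi$. Both series converge absolutely.
\end{lemma}

\begin{proof}
Sum the increments of $\one_Y$ along each path from $x$ to $y$, and weight the path by its probability. This gives
$$\big(\one_Y(y)-\one_Y(x)\big)G(x,y)=\sum_{u,v}G(x,u)\,j_Y(u,v)\,G(v,y).$$
The rearrangement is legitimate because $\sum_{u,v}G(x,u)\mu(u^{-1}v)G(v,y)=\sum_nn\mu^n(x^{-1}y)$ is finite. The edges of $Y$ accumulate neither at $\xi$ nor at $\eta$. By Fact \ref{fact-naim}, we therefore have
$$G(v,y)\le c\,G(e,y)G(v,e),\qquad G(x,u)\le c\,G(x,e)G(e,u)$$
for all edges $(u,v)$, when $y$ is near $\xi$ and $x$ is near $\eta$ respectively. Divide by $G(e,y)$ and let $y\to\xi$. Then divide by $G(x,e)$ and let $x\to\eta$. Dominated convergence applies both times.
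\end{proof}

\subsection{Series along two subgroups}

Let $C\le\Gamma$ satisfy $\Omega_C\ne\emptyset$, and let $U\subseteq\Omega_C$ be compact with non-empty interior. The kernel $\Theta$ is bounded away from $0$ and $\infty$ on $(C\cup\Lambda_C)\times U$. So $K(h,\xi)$ is comparable to $G(h^{-1})$ for $h\in C$ and $\xi\in U$. Each point lies in a bounded number of the sets $hU$, and $\int_UK(h,\xi)\,d\nu(\xi)=\nu(h^{-1}U)$. It follows that
\begin{equation}\label{eq-summable}
\sum_{h\in C}G(h)<\infty,\qquad \sum_{h\in C}\sup_U|hm|<\infty\quad(m\in V).
\end{equation}
The second estimate also holds in $\check V$.

For a finite-dimensional subspace $W\subseteq V$, let $\langle W\rangle_C$ be the space of functions on $\Omega_C$ of the form
$$\sum_{h\in C}hw_h,\qquad w_h\in W,\qquad\sum_{h}\|w_h\|_\infty<\infty .$$
These series converge locally uniformly on $\Omega_C$. The following proposition is the main new ingredient.

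\begin{prop}[Transversality]\label{prop-trans}
Let $C,D\le\Gamma$ have disjoint limit sets, both different from $\bd$, and let $W\subseteq V$ be finite-dimensional. Then the space
$$N=\{f\in V:\ f|_{\Omega_C}\in\langle W\rangle_C\ \text{ and }\ f|_{\Omega_D}\in\langle W\rangle_D\}$$
is finite-dimensional.
\end{prop}

\begin{proof}
Write $\bd=U\cup U'$ with $U\subseteq\Omega_C$ and $U'\subseteq\Omega_D$ compact. The group $C$ acts unitarily on $\mathcal H=\ell^2(C;L^2(U,\nu))$ by left translations. Define an equivariant map $T:V\to\mathcal H$ by $(Tf)(h)=(h^{-1}f)|_U$. Since $K(h^{-1},\xi)$ is bounded for $h\in C$ and $\xi\in U$, a change of variables gives
$$\|(Tf)(h)\|^2=\int_UK(h^{-1},\xi)^2f(h\xi)^2\,d\nu(\xi)\le c\int_{hU}f^2\,d\nu .$$
Summing over $h$, we get $\|Tf\|\le c\|f\|_{L^2(\nu)}$.

Let $w_1,\dots,w_k$ be a basis of $W$. Consider the equivariant operator $\ell^2(C)^k\to\mathcal H$ sending the basis vector $\delta_{h,l}$ to $T(hw_l)$. It is bounded, because $h\mapsto\|(Tw_l)(h)\|$ is summable by \eqref{eq-summable}. Let $\mathcal E$ be the closure of its range, and $I$ the partial isometry of its polar decomposition. Then $I$ is equivariant and has range $\mathcal E$. Denote by $\mathrm{ev}:\mathcal H\to L^2(U,\nu)$ the evaluation at $e$. Its Hilbert--Schmidt norm on $\mathcal E$ satisfies
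$$\|\mathrm{ev}|_{\mathcal E}\|_{HS}^2=\|\mathrm{ev}\circ I\|_{HS}^2=\sum_{l=1}^k\sum_{h\in C}\|(I\delta_{e,l})(h^{-1})\|^2=\sum_{l=1}^k\|I\delta_{e,l}\|^2\le k .$$

If $f\in N$ and $f=\sum hw_h$ on $\Omega_C$, then $Tf=\sum T(hw_h)$ with convergence in norm. So $Tf\in\mathcal E$, and $f|_U=\mathrm{ev}(Tf)$. Hence any family $f_1,\dots,f_n\in N$ that is orthonormal in $L^2(\nu)$ satisfies $\sum_j\int_Uf_j^2\,d\nu\le ck$. The same argument for $D$ gives this bound on $U'$. Adding the two, we obtain $n\le ck$.
\end{proof}

\section{Rigidity of the walks}\label{sec-proof}

We now prove Theorems \ref{thm-class} and \ref{thm-equal}. Until Section \ref{sec-end}, the group satisfies (H), the measures $\mu_1,\mu_2$ are admissible, and $\nu_1,\nu_2$ are not mutually singular. We fix $\gamma,C,A$, and in case (b) also $D,B$, as in Lemma \ref{lem-walls}.

By Lemma \ref{lem-naim}, the two walks define the same spaces $V$ and $\check V$. Densities are taken with respect to $\nu_1$ and $\check\nu_1$. We view the algebraic tensor product $\check V\otimes V$ as a space of functions of $(\eta,\xi)$, with the diagonal action of $\Gamma$. Put $\kappa_1=\check\nu_1$ and $\kappa_2=\psi\check\nu_1$. Multiply the identities of Lemma \ref{lem-flux} for $\mu_2$ by $\phi(\xi)$ and by $\psi(\eta)\phi(\xi)$ respectively. For both $i=1,2$, we obtain
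\begin{align}
\big(\one_Y(\xi)-\one_Y(x)\big)(x\nu_i)(\xi)&=\sum_{u,v}G_i(x,u)\,j^i_Y(u,v)\,(v\nu_i)(\xi),\label{eq-one}\\
\big(\one_Y(\xi)-\one_Y(\eta)\big)\Theta_1(\eta,\xi)&=\sum_{u,v}(u\kappa_i)(\eta)\,j^i_Y(u,v)\,(v\nu_i)(\xi).\label{eq-two}
\end{align}
The left-hand side of \eqref{eq-two} does not depend on $i$.

Let $E_i$ be a finite set of representatives for the $C$-orbits of $\mu_i$-edges of $A$. We define the \emph{flux tensors}
$$\beta_i=\sum_{(u,v)\in E_i}j^i_A(u,v)\;u\kappa_i\otimes v\nu_i\ \in\check V\otimes V .$$
Reflecting the walks reverses the edges and changes the sign of $j^i_Y$. So every argument below has a mirror version, in which $V$ and $\check V$ are exchanged.

The ring $P=\R[C]$ is a principal ideal domain, and \emph{$V,\check V$ are torsion-free $P$-modules}. Indeed, in case (b), a torsion element would produce a non-zero atomless complex measure $m$ with $\gamma m=zm$. Comparing total variations gives $|z|=1$, so $|m|$ is $\gamma$-invariant. But a finite $\gamma$-invariant measure is carried by $\{\gamma^+,\gamma^-\}$.

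\subsection{Half of a wall}

Suppose we are in case (b). Put $Q=A\cap B$ and $\Omega=\Omega_C\cap\Omega_D$. The set $\Omega$ is dense, and its points are regular for $A$ and $Q$. We have
\begin{equation}\label{eq-leibniz}
j^i_Q(u,v)=\one_B(v)\,j^i_A(u,v)+\one_A(u)\,j^i_B(u,v).
\end{equation}
For $(u,v)\in E_i$, the equality $\one_B(\gamma^nv)=\one_{\{n\ge0\}}$ fails for only finitely many $n$.

Choose a finite-dimensional space $W\subseteq V$ that contains $v\nu_i$ for the following edges $(u,v)$: those of $E_i$, their finitely many exceptional translates just mentioned, and representatives of the $D$-orbits of $\mu_i$-edges of $B$. Let $N$ be the finite-dimensional space given by Proposition \ref{prop-trans}.

Let $\alpha=(\alpha_1,\alpha_2)$ be a pair of functions on $\Gamma$ that are summable on every bounded neighbourhood of $C\cup D$. For $Y=A$ or $Q$, define a function on $\Omega$ by
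$$J_Y(\alpha)=\sum_{i=1}^2\sum_{u,v}\alpha_i(u)\,j^i_Y(u,v)\,v\nu_i .$$
Let $t_n(\alpha)\in\gamma^nW$ be the contribution of the edges in $\gamma^nE_1$ and $\gamma^nE_2$ to $J_A(\alpha)$. Finally, let
$$H(\alpha)=\sum_{n\ge0}t_n(\alpha)\in\langle W\rangle_C .$$

\begin{lemma}\label{lem-half}
If $J_Q(\alpha)$ coincides on $\Omega$ with an element $m$ of the module $PW$, then $H(\alpha)-m$ extends to an element of $N$.
\end{lemma}

\begin{proof}
By \eqref{eq-leibniz} and the choice of $W$, the difference $H(\alpha)-J_Q(\alpha)$ agrees on $\Omega$ with an element of $\langle W\rangle_D$. It also agrees there with $H(\alpha)-m\in\langle W\rangle_C$. These two functions glue to a continuous function on $\Omega_C\cup\Omega_D=\bd$.
\end{proof}

\begin{prop}[Equality of the flux classes]\label{prop-class}
In both cases of Lemma \ref{lem-walls},
$$\beta_1-\beta_2\in(1-\gamma)(\check V\otimes V).$$
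\end{prop}

\begin{proof}
In case (a), identity \eqref{eq-two} for $Y=A$ says that $\beta_1=\beta_2$.

In case (b), consider the continuous function $\omega=\sum_{n\ge0}\gamma^n(\beta_1-\beta_2)$ on $\Omega_C\times\Omega_C$. Given $\eta\in\Omega$, set $\alpha_1(u)=(u\kappa_1)(\eta)$ and $\alpha_2(u)=-(u\kappa_2)(\eta)$. This pair has the required summability by \eqref{eq-summable}. We have $H(\alpha)=\omega(\eta,\cdot)$, and $J_Q(\alpha)=0$ by \eqref{eq-two}. By Lemma \ref{lem-half}, the function $\omega(\eta,\cdot)$ extends to an element of $N$. The mirror argument shows that $\omega(\cdot,\xi)$ extends to an element of $\check V$ for each $\xi\in\Omega$.

Since $\Omega$ is dense, there are points $\xi_1,\dots,\xi_k\in\Omega$ such that the evaluations at these points form a basis of the dual of $N$. Let $f_1,\dots,f_k$ be the dual basis of $N$. The tensor $\widetilde\omega=\sum_l\omega(\cdot,\xi_l)\otimes f_l\in\check V\otimes V$ agrees with $\omega$ on $\Omega\times\Omega$, hence on $\Omega_C\times\Omega_C$. Thus $(1-\gamma)\widetilde\omega=\beta_1-\beta_2$ on this dense set, and so everywhere.
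\end{proof}

\subsection{Positivity}

We say that a $\Gamma$-invariant subspace $S\subseteq V$ \emph{carries the flux} if
$$\beta_1\in\check V\otimes S+(1-\gamma)(\check V\otimes V).$$
The mirror definition applies to subspaces of $\check V$.

\begin{prop}\label{prop-pos}
A $\Gamma$-invariant subspace of $V$ or $\check V$ that carries the flux contains a strictly positive element.
\end{prop}

\begin{proof}
By symmetry we treat $S\subseteq V$. Only $\mu_1$ is involved, so we drop the index. Write $\beta=s+(1-\gamma)\omega$ with $s\in\check V\otimes S$ and $\omega\in\check V\otimes V$. Fix $\eta\in\Omega_C$ with $\one_A(\eta)=0$, and let $O$ be the non-empty open set $\{\xi\in\Omega_C:\one_A(\xi)=1\}$.

\smallskip
\emph{Step 1: on $\Omega_C$, the function $\one_O\,\Theta(\eta,\cdot)$ is the pointwise limit of a uniformly bounded sequence in $S$.} This function is bounded, as $O$ avoids a neighbourhood of $\eta$. In case (a) it equals $\beta(\eta,\cdot)\in S$ by \eqref{eq-two}, so consider case (b). Put $\tau_+=\sum_{n\ge0}\gamma^n\beta$ and $\tau_-=\sum_{n<0}\gamma^n\beta$.

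By Fact \ref{fact-naim} and \eqref{eq-summable}, the series $\tau_+$ converges uniformly when both variables stay away from $\gamma^+$. It is also bounded on the points of $\Omega_C\times\Omega_C$ near $(\gamma^-,\gamma^+)$. Indeed, by \eqref{eq-two} for $Y=Q$ and by \eqref{eq-leibniz}, it differs there from $(\one_Q(\xi')-\one_Q(\eta'))\Theta(\eta',\xi')$ by a function continuous on $\Omega_D\times\Omega_D$. Hence $\tau_+(\eta',\xi')$ is bounded for $\eta'\in\Omega_C$ near $\gamma^-$ and all $\xi'\in\Omega_C$. Using $A\setminus B$ in place of $Q$, the same holds for $\tau_-$ with $\eta'$ near $\gamma^+$.

For $L\geq1$, identity \eqref{eq-two} for $Y=A$ gives, on $\Omega_C$,
$$\sum_{-L\le n<L}(\gamma^ns)(\eta,\cdot)=\one_O\,\Theta(\eta,\cdot)-\big(\gamma^L(\tau_+-\omega)+\gamma^{-L}(\tau_-+\omega)\big)(\eta,\cdot).$$
The left-hand side lies in $S$. As $\gamma^{\mp L}\eta\to\gamma^\mp$, the error term at $\xi$ is, for large $L$, at most
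$$c\sum_\pm\check K(\gamma^{\pm L},\eta)K(\gamma^{\pm L},\xi)\le c\sum_\pm G(e,\gamma^{\pm L})K(\gamma^{\pm L},\xi).$$
By Fact \ref{fact-naim}, this is uniformly bounded and tends to $0$ for each $\xi\in\Omega_C$. This proves Step 1. In particular $S\ne0$.

\smallskip
Assume now that $S$ has no strictly positive element. By the Hahn--Banach theorem, there is a probability measure $\theta$ on $\bd$ such that $\int m(\xi)\,d\theta(\xi)=0$ for all $m\in S$.

\smallskip
\emph{Step 2: $\theta$ has no atom.} Suppose $\theta(\{\xi_0\})>0$. Let $x_n\to\xi_0$ along a geodesic ray from $e$, and pass to a subsequence such that $x_n^{-1}\xi_0\to\zeta$. By Fact \ref{fact-naim}, the functions $K(x_n,\cdot)/K(x_n,\xi_0)$ are uniformly bounded and tend to $0$ outside $\xi_0$. For $m\in S$, we deduce
$$0=\int\frac{K(x_n,\xi)}{K(x_n,\xi_0)}\,m(x_n^{-1}\xi)\,d\theta(\xi)\longrightarrow\theta(\{\xi_0\})\,m(\zeta).$$
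So all elements of $S$ vanish at $\zeta$. By invariance they vanish on the dense orbit $\Gamma\zeta$, which contradicts $S\ne0$.

\smallskip
The set $\Lambda_C$ has at most two points, so Steps 1 and 2 give $\theta(O)=0$. For $g\in\Gamma$, the functional $m\mapsto\int gm\,d\theta$ also vanishes on $S$, and it is given by a positive measure equivalent to $g^{-1}\theta$. Hence $\theta(gO)=0$ for all $g$. This is absurd, because the sets $gO$ cover $\bd$.
\end{proof}

\subsection{A common hitting distribution}

\begin{prop}\label{prop-hit}
There are finitely supported probability measures $a_1,a_2$ with $a_1\nu_1=a_2\nu_2$.
\end{prop}

\begin{proof}
For a $P$-module $M$, put $\mathcal T(M)=(\check V\otimes M)/(1-\gamma)(\check V\otimes M)$. This is $\check V\otimes_PM$, where $\gamma$ acts on the right of $\check V$ through $\gamma^{-1}$. A torsion-free module over a principal ideal domain is flat, so the functor $\mathcal T$ is exact.

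Let $M_i=R\nu_i\subseteq V$ and $S=M_1\cap M_2$. We have $\beta_i\in\check V\otimes M_i$. Apply $\mathcal T$ to the exact sequence
$$0\longrightarrow S\longrightarrow M_1\oplus M_2\longrightarrow V,$$
whose last map is the difference. By Proposition \ref{prop-class}, the class of $(\beta_1,\beta_2)$ maps to zero in $\mathcal T(V)$, so it comes from $\mathcal T(S)$. Thus $S$ carries the flux.

Proposition \ref{prop-pos} gives a strictly positive element $a_1\nu_1=a_2\nu_2$ with $a_i\in R$. As $p_i\nu_i=0$, Lemma \ref{lem-bal} lets us assume $a_i\ge0$. The two masses $\eps(a_i)$ are equal and positive, and we divide by their common value.
\end{proof}

\subsection{From hitting distributions to Green functions}

\begin{prop}\label{prop-green}
Let $a_1,a_2$ be any finitely supported probability measures with $a_1\nu_1=a_2\nu_2$. There are finitely supported probability measures $b_1,b_2$ with $\lambda_1a_1G_1b_1\equiv\lambda_2a_2G_2b_2$.
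\end{prop}

\begin{proof}
For $x\in\Gamma$, consider the pair of functions $\alpha^x=(xa_1G_1,\,-xa_2G_2)$. It has the required summability by \eqref{eq-summable}. Apply \eqref{eq-one} at the points $xg$, average with the weights $a_i(g)$, and subtract. The terms containing $\one_Y(\xi)$ cancel because $xa_1\nu_1=xa_2\nu_2$. We are left with
\begin{equation}\label{eq-defect}
J_Y(\alpha^x)=e_Y(x):=\sum_g\one_Y(xg)\big(a_2(g)\,xg\nu_2-a_1(g)\,xg\nu_1\big).
\end{equation}
Let $F$ be the union of the supports of $a_1,a_2$. Then $e_Y(x)=0$ whenever $\one_Y$ is constant on $xF$. So $e_A$ vanishes outside finitely many cosets $Cx$, and $e_A(\gamma x)=\gamma e_A(x)$. We enlarge $W$ so that $e_A(x)\in PW$ for all $x$, and we define $N$ from this new space. In case (a), we take for $W$ the span of the $e_A(x)$ and of the $v\nu_i$ with $(u,v)\in E_i$, and we set $N=0$. There $J_A$ is a finite sum, given by the same formula.

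The $P$-module $M=P(W+N)$ is finitely generated and torsion-free. Let $m_1,\dots,m_k$ be a basis of it, and let $\pi_l:M\to\R$ be the coordinate of $m_l$ in the real basis $\{hm_j:h\in C,\ j\le k\}$. For each $m\in M$, only finitely many of the numbers $\pi_l(hm)$, $h\in C$, are non-zero. We may therefore define $b_{i,l}\in R$ by
$$\check b_{i,l}(u)=\sum_vj^i_A(u,v)\,\pi_l(v\nu_i).$$
We claim that
\begin{equation}\label{eq-claim}
\big(a_1G_1b_{1,l}-a_2G_2b_{2,l}\big)(x^{-1})=\pi_l(e_A(x))\qquad(x\in\Gamma).
\end{equation}

In case (a), this is the image of \eqref{eq-defect} under $\pi_l$. In case (b), the left-hand side is the finite sum $\sum_{n\in\Z}\pi_l(t_n(\alpha^x))$. Fix $x$ and take $L$ large. Then $\gamma^LxF\subseteq B$, while $\gamma^{-L}xF$ is disjoint from $B$. So $e_Q(\gamma^Lx)=\gamma^Le_A(x)$ and $e_Q(\gamma^{-L}x)=0$. By \eqref{eq-defect} and Lemma \ref{lem-half},
$$H(\alpha^{\gamma^Lx})\in\gamma^Le_A(x)+N,\qquad H(\alpha^{\gamma^{-L}x})\in N .$$
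Since $t_n(\alpha^{\gamma x})=\gamma\,t_{n-1}(\alpha^x)$, it follows that
$$\sum_{-L\le n<L}t_n(\alpha^x)=\gamma^{-L}H(\alpha^{\gamma^Lx})-\gamma^{L}H(\alpha^{\gamma^{-L}x})\ \in\ e_A(x)+\gamma^{-L}N+\gamma^LN .$$
As $N$ is finite-dimensional, $\pi_l$ vanishes on $\gamma^{\pm L}N$ for large $L$. This proves \eqref{eq-claim}.

The right-hand side of \eqref{eq-claim} is non-zero for finitely many $x$ only. So $\check b_{1,l}\check\nu_1$ belongs to
$$\check S=\{\check b_1\check\nu_1\ :\ b_1,b_2\in R,\ \ a_1G_1b_1\equiv a_2G_2b_2\}.$$
This subspace of $\check V$ is $\Gamma$-invariant, because the relation is preserved by right translations. In the definition of $\beta_1$, expand $v\nu_1=\sum_l\sum_{h\in C}\pi_l(hv\nu_1)\,h^{-1}m_l$. Modulo $(1-\gamma)(\check V\otimes V)$, we may replace $u\check\nu_1\otimes h^{-1}m_l$ by $hu\check\nu_1\otimes m_l$, and $\beta_1$ becomes $\sum_l\check b_{1,l}\check\nu_1\otimes m_l$. Hence $\check S$ carries the flux.

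By Proposition \ref{prop-pos}, there are $b_1,b_2\in R$ with $a_1G_1b_1\equiv a_2G_2b_2$ and $\check b_1\check\nu_1$ strictly positive. Lemma \ref{lem-occ} for the reflected walks gives $\check b_1\check\nu_1/\lambda_1=\check b_2\check\nu_2/\lambda_2$. So $\check b_2\check\nu_2$ is strictly positive too, and $\eps(b_1)/\lambda_1=\eps(b_2)/\lambda_2>0$. Adding an element of $p_iR$ to $b_i$ does not change its mass, and changes $a_iG_ib_i$ by an element of $R$. By Lemma \ref{lem-bal}, we may thus assume $b_i\ge0$. It remains to normalize $b_1$ and $b_2$.
\end{proof}

\subsection{End of the proofs}\label{sec-end}

\begin{proof}[Proof of Theorem \ref{thm-class}]
Propositions \ref{prop-hit} and \ref{prop-green} show that item 1 implies items 3 and 4. Item 3 implies item 1, as $a_i\nu_i$ is equivalent to $\nu_i$. Item 4 implies item 2, as $a_iG_ib_i$ is comparable to $G_i$. Finally, item 2 implies item 1 by Lemma \ref{lem-occ} with $a=b=1$.
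\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-equal}]
The condition is sufficient by Lemma \ref{lem-occ}. Conversely, let $\nu_1=\nu_2$. Proposition \ref{prop-green} with $a_1=a_2=1$ gives a positive function $f$, tending to $0$ at infinity, that belongs to $G_iR+R=G_iR$ for both $i$. Let $f'\equiv f$ be given by Lemma \ref{lem-trunc}, and set $b_i'=p_if'$. Then $f'=G_1b'_1=G_2b'_2$, where the $b_i'\in R$ are non-negative and non-zero. Lemma \ref{lem-occ} shows that $\eps(b'_1)/\lambda_1=\eps(b'_2)/\lambda_2$, and we normalize.
\end{proof}

\section{Free groups and Fuchsian groups}\label{sec-factor}

We deduce the three corollaries of the introduction.

\begin{proof}[Proof of Corollary \ref{cor-fuchs}]
If $\Gamma$ is cocompact, it satisfies (H) and $\bd$ is the circle. Otherwise $\Gamma$ is virtually free and again satisfies (H). In that case, there is a continuous equivariant map from $\bd$ to the circle that is injective outside a countable set. It identifies the harmonic measures on the two spaces, since they have no atom. We conclude by Theorem \ref{thm-class}.
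\end{proof}

\subsection{Factorization in the group algebra}

Let $\Gamma$ be a free group or a closed orientable surface group. By Linnell \cite{Lin}, the division closure $\DD$ of $R$ in the algebra of operators affiliated with the von Neumann algebra of $\Gamma$ is a skew field. It contains $G=p^{-1}$. An $n\times n$ matrix over $R$ is called \emph{full} if it is not a product of an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix over $R$. We need the following results.

\begin{fact}\label{fact-alg}
\begin{itemize}
\item[(a)] \emph{(\cite{Cohn,Lew,Lin})} If $\Gamma$ is free, a square matrix over $R$ is invertible over $\DD$ if and only if it is full.
\item[(b)] \emph{(\cite[Section 3.2]{Cohn})} If $\Gamma$ is free, the left modules $R^n/R^n\bX$ with $\bX$ full, called torsion modules, are stable under direct sums, kernels, images and cokernels. They form an abelian category in which every object has finite length. The composition factors of $R/Rp$ in this category are the modules $R/Rd$, where $d$ runs through the factors in a factorization of $p$ into irreducible elements.
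\item[(c)] \emph{(\cite{HLA})} If $\Gamma$ is a closed orientable surface group, a square matrix $\bX$ over $R$ is invertible over $\DD$ if and only if $\bX\oplus I_k$ is full for all $k\ge0$.
\end{itemize}
\end{fact}

\subsection{Free groups}

Let $\Gamma$ be free, with the word length of a free basis. The measures are only assumed to be non-elementary, unless stated otherwise.

\begin{lemma}\label{lem-simple}
If $p=qd$ with $q,d\in R$, then exactly one of $q,d$ has mass zero.
\end{lemma}

\begin{proof}
At least one does, since $\eps$ is multiplicative. Suppose both do. In $\DD$ we have $dGq=1$. Let $\chi$ be a smooth function on $\R$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Then
$$1=\sum_x(dGq)(x)\,\chi(|x|/n)=\sum_yG(y)\sum_{g,h}d(g)q(h)\,\chi(|gyh|/n).$$
Let $r$ bound the lengths in the supports of $d$ and $q$, and let $n$ be large. The inner sum vanishes if $|y|\le2r$ or $|y|\ge2n$. For $|y|>2r$ we have
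$$|gyh|=|y|+(|gy|-|y|)+(|yh|-|y|).$$
Expand $\chi$ at $|y|/n$. The terms of order $0$ and $1$ cancel because $\eps(d)=\eps(q)=0$, so the inner sum is $O(n^{-2})$. By Lemma \ref{lem-occ}, $\sum_{|y|\le2n}G(y)=O(n)$. We get $1=O(1/n)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-free} (a)]
Suppose $p_i=q_id$ with $\eps(d)=0$. Then $G_1q_1=d^{-1}=G_2q_2$, and $\eps(q_i)\ne0$ by Lemma \ref{lem-simple}. Lemma \ref{lem-occ} gives $\eps(q_1)\nu_1/\lambda_1=\eps(q_2)\nu_2/\lambda_2$, so $\nu_1=\nu_2$.

Conversely, suppose $\nu_1=\nu_2=\nu$. Let $[x]\subseteq\bd$ be the set of infinite reduced words beginning with $x$, and put $f(x)=\nu([x])$. This function tends to $0$ at infinity, as $\nu$ has no atom. If $|x|>|g|$, then $g^{-1}[x]=[g^{-1}x]$. So stationarity shows that $b_i=p_if$ is finitely supported. The function $f-G_ib_i$ is fixed by $\mu_i$ and tends to $0$ at infinity, hence it vanishes. Since $\sum_{|x|\le n}f(x)=n+1$, Lemma \ref{lem-occ} gives $\eps(b_i)=\lambda_i\ne0$.

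The matrix $\left(\begin{smallmatrix}p_1&b_1\\ p_2&b_2\end{smallmatrix}\right)$ annihilates the column with entries $f,-1\in\DD$. By Fact \ref{fact-alg} (a), it is not full. This means that $p_i=q_id$ and $b_i=q_ib$ for some $q_1,q_2,d,b\in R$. We have $\eps(q_1)\ne0$ because $\eps(b_1)\neq0$, and therefore $\eps(d)=0$.
\end{proof}

\noindent{\bf Remark}. The proof shows that $\eps(q_i)/\lambda_i$ does not depend on $i$. Take Fourier transforms of $1-\mu_i=q_id$ in the abelianization and expand them at the trivial character. The first two derivatives return B\'enard's invariants, the normalized mean and the normalized covariance in the centered case.

\begin{proof}[Proof of Corollary \ref{cor-free} (b)]
The first claim follows from Lemma \ref{lem-simple}. Write $p_i=q_id_iq_i'$, where $q_i,q_i'$ have non-zero mass. Then $d_i^{-1}=q_i'G_iq_i$. We now assume that the measures are admissible.

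Suppose there is an isomorphism $R/Rd_2\to R/Rd_1$, sending the class of $1$ to the class of $s$. Then $d_2s=s'd_1$ for some $s'\in R$. Surjectivity means $Rs+Rd_1=R$, so $\eps(s)\ne0$. The relation $sd_1^{-1}=d_2^{-1}s'$ reads $sq_1'G_1q_1=q_2'G_2q_2s'$. By Lemma \ref{lem-occ},
$$\frac{\eps(q_1)}{\lambda_1}\,sq_1'\nu_1=\frac{\eps(q_2s')}{\lambda_2}\,q_2'\nu_2 .$$
This measure has non-zero mass, and it is absolutely continuous with respect to both $\nu_1$ and $\nu_2$. So these are not singular, and they are equivalent by Lemma \ref{lem-naim}.

Conversely, suppose $\nu_1,\nu_2$ are not singular. By Theorem \ref{thm-class}, there are finitely supported probability measures $a_i,b_i$ such that $r=\lambda_1a_1G_1b_1-\lambda_2a_2G_2b_2$ lies in $R$. The matrix on the left below has zero Schur complement over $\DD$, so it factors as
$$\begin{pmatrix}p_1&0&\lambda_1b_1\\0&p_2&-\lambda_2b_2\\a_1&a_2&r\end{pmatrix}=\begin{pmatrix}\bX\\ \mathbf x\end{pmatrix}\begin{pmatrix}\bY&\mathbf y\end{pmatrix}$$
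with $\bX,\bY$ of size $2\times2$. These two matrices are full, as their product $\mathrm{diag}(p_1,p_2)$ is invertible over $\DD$. Apply $\eps$ to all entries. We find $\eps(\bX)\ne0$, $\eps(\bX)\eps(\bY)=0$ and $\eps(\mathbf x)\eps(\bY)=(1,1)$. So the rows of $\eps(\bY)$ span the line $\R(1,1)$.

Put $M_i=R/Rp_i$ and $M=R^2\bY/R^2\bX\bY\subseteq M_1\oplus M_2$. This is a torsion module, being isomorphic to $R^2/R^2\bX$. The masses of the two coordinates agree on $M$, and they define a non-zero morphism from $M$ to the trivial module $\R$. This morphism vanishes on $M\cap M_1$ and on $M\cap M_2$, so it factors through the torsion module
$$M'=M/(M\cap M_1+M\cap M_2).$$
Hence some composition factor of $M'$ has a non-zero morphism to $\R$. Now $M'$ is a quotient of the projection of $M$ to $M_i$, for each $i$. Our factor is therefore a composition factor of both $M_1$ and $M_2$. A module $R/Rd$ has a non-zero morphism to $\R$ only if $\eps(d)=0$. So this factor is isomorphic to both $R/Rd_1$ and $R/Rd_2$.
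\end{proof}

\subsection{Surface groups}

\begin{proof}[Proof of Corollary \ref{cor-surf}]
The $2\times2$ matrix in \eqref{eq-stable} is singular over $\DD$ if and only if $G_1b_1=G_2b_2$. The criterion thus follows from Theorem \ref{thm-equal}, Lemma \ref{lem-occ} and Fact \ref{fact-alg} (c).

Suppose the weights are rational. Fix $k$ and a finite set containing the supports of all the unknowns. The criterion becomes a finite system of real polynomial equations and inequalities with rational coefficients, whose solvability is decidable by Tarski's theorem. Running through all choices gives a procedure that stops exactly when $\nu_1=\nu_2$.

For the opposite case, realize $\Gamma$ as a lattice of $PSL_2(\R)$ with algebraic entries. Consider the functions
$$\sum_{i=1}^2\Big(f_i-\sum_g\mu_i(g)\,f_i\circ g\Big),\qquad f_1,f_2\in C(S^1).$$
A probability measure annihilates all of them if and only if it is stationary for both walks. By the Hahn--Banach theorem, $\nu_1\ne\nu_2$ if and only if one of these functions is everywhere positive. By density, we may restrict to trigonometric polynomials $f_1,f_2$ with rational coefficients, and positivity is then decidable. This gives a procedure that stops exactly when $\nu_1\ne\nu_2$. We run the two procedures in parallel.
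\end{proof}

\section{Open questions}\label{sec-open}

We close with three problems that our method leaves open.

\begin{itemize}
\item (Higher dimension) Do Theorems \ref{thm-class} and \ref{thm-equal} hold for closed hyperbolic $3$-manifold groups? Proposition \ref{prop-trans} applies to general subgroups, but Section \ref{sec-proof} uses in an essential way that $\R[C]$ is a principal ideal domain.

\item (Size of the supports) On a surface group, can the supports of $a_i,b_i$ be bounded explicitly in terms of those of $\mu_1,\mu_2$?

\item (Realization) Which measure classes on the boundary of a surface group contain the harmonic measure of a finitely supported walk?
\end{itemize}

\small
\begin{thebibliography}{99}

\bibitem{Anc} A.~Ancona. Positive harmonic functions and hyperbolicity. In \emph{Potential theory, surveys and problems}, Lecture Notes in Math. 1344, Springer, 1988.

\bibitem{Ben22} T.~B\'enard. Winding of geodesic rays chosen by a harmonic measure. arXiv:2211.15232.

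\bibitem{Ben26} T.~B\'enard. Proof of the singularity conjecture for discrete subgroups of $\mathrm{SL}_2(\R)$. arXiv:2609.17506.

\bibitem{BW} N.~Bergeron and D.~Wise. A boundary criterion for cubulation. \emph{Amer. J. Math.} 134, 2012.

\bibitem{BHM} S.~Blach\`ere, P.~Ha\"issinsky and P.~Mathieu. Harmonic measures versus quasiconformal measures for hyperbolic groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 44, 2011.

\bibitem{Bog} N.~Bogachev. Singularity of harmonic measures for hyperbolic lattices. arXiv:2609.40357.

\bibitem{CT} S.~Cantrell and R.~Tanaka. Invariant measures of the topological flow and measures at infinity on hyperbolic groups. \emph{J. Mod. Dyn.} 20, 2024.

\bibitem{CS} P.-E.~Caprace and M.~Sageev. Rank rigidity for CAT(0) cube complexes. \emph{Geom. Funct. Anal.} 21, 2011.

\bibitem{Cohn} P.~M.~Cohn. \emph{Free ideal rings and localization in general rings}. Cambridge University Press, 2006.

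\bibitem{DR} G.~Duchamp and C.~Reutenauer. Un crit\`ere de rationalit\'e provenant de la g\'eom\'etrie non commutative. \emph{Invent. Math.} 128, 1997.

\bibitem{For} B.~Forghani. Transformations of random walks on groups via Markov stopping times. arXiv:1209.4314.

\bibitem{FK} B.~Forghani and V.~Kaimanovich. Singularity of compound stationary measures. arXiv:2503.09770.

\bibitem{FM} B.~Forghani and K.~Mallahi-Karai. Positive harmonic functions of transformed random walks. arXiv:1610.04573.

\bibitem{Gou} S.~Gou\"ezel. Martin boundary of random walks with unbounded jumps in hyperbolic groups. \emph{Ann. Probab.} 43, 2015.

\bibitem{HLA} F.~Henneke and D.~L\'opez-\'Alvarez. Pseudo-Sylvester domains and skew Laurent polynomials over firs. arXiv:2006.08454.

\bibitem{INO} M.~Izumi, S.~Neshveyev and R.~Okayasu. The ratio set of the harmonic measure of a random walk on a hyperbolic group. \emph{Israel J. Math.} 163, 2008.

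\bibitem{Kai00} V.~Kaimanovich. The Poisson formula for groups with hyperbolic properties. \emph{Ann. of Math.} 152, 2000.

\bibitem{Kai26} V.~Kaimanovich. Quasi-product and multiplicative Markov measures, Radon--Nikodym problem, random walks: the free group case. arXiv:2611.18853.

\bibitem{KLP} V.~Kaimanovich and V.~Le Prince. Matrix random products with singular harmonic measure. \emph{Geom. Dedicata} 150, 2011.

\bibitem{KT} P.~Kosenko and G.~Tiozzo. Singularity of harmonic measure for finitely supported random walks. arXiv:2609.19115.

\bibitem{Lew} J.~Lewin. Fields of fractions for group algebras of free groups. \emph{Trans. Amer. Math. Soc.} 192, 1974.

\bibitem{Lin} P.~Linnell. Division rings and group von Neumann algebras. \emph{Forum Math.} 5, 1993.

\bibitem{Woess} W.~Woess. \emph{Random walks on infinite graphs and groups}. Cambridge University Press, 2000.

\end{thebibliography}

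\end{document}
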